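\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ee}{\varepsilon}
\newcommand{\gs}{\mathfrak{g}}
\newcommand{\sumstar}{\sideset{}{^{*}}\sum}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Shifted convolution sums beyond the Plancherel bound]{Shifted Convolution Sums of Arbitrary Rank to Smooth Moduli: Beyond the Plancherel Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
After Voronoi summation, a shifted convolution sum modulo $q$ becomes a bilinear form whose kernel is an essentially unitary matrix of complete character sums. For long dual sums one falls back on Plancherel's identity, and for $\GL(3)\times\GL(3)$ this returns exactly the trivial bound. For smooth squarefree $q$, we save a power over the Plancherel bound in every rank and for all dual lengths up to $q^{1-\eta}$. For $\GL(3)\times\GL(3)$ sums of length $X$, this covers moduli up to $X^{1/2-\ee}$, whereas pointwise square-root cancellation reaches $X^{2/5}$. We also bound bilinear forms with hyper-Kloosterman sums of any rank by $q^{1/2-\delta}\|\alpha\|\|\beta\|$ in the optimal range of lengths, and prove that the second moment of twisted modular $L$-functions is equidistributed with respect to the angle of the Gauss sum. The $\GL(3)\times\GL(3)$ problem with a single shift lies at the excluded endpoint and is not solved here.

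The proof rests on a non-commutative form of the $q$-van der Corput method. Each application of Cauchy's inequality replaces the matrix by a conjugate of a diagonal matrix and removes one factor of the modulus. At the remaining primes, a convexity inequality for the ranks of successive $\ell$-adic Fourier transforms shows that the iterated conjugates have small entries.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi_1$ and $\pi_2$ be cusp forms on $\GL(n_1)$ and $\GL(n_2)$, and let $\lambda_{\pi_i}(m)$ be the coefficients of their standard $L$-functions. The shifted convolution problem asks for a power saving over the bound $X^{1+\ee}$ in
\begin{align*}
D(h)=\sum_{m}\lambda_{\pi_1}(m)\lambda_{\pi_2}(m+h)V_1\Big(\frac mX\Big)V_2\Big(\frac{m+h}X\Big),
\end{align*}
where $V_1,V_2$ are smooth weights and $h\ne0$. Sums of this kind govern the off-diagonal terms in moments of $L$-functions.

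For $\GL(2)\times\GL(2)$ the theory is classical. For $\GL(3)\times\GL(2)$, a power saving was obtained by Munshi \cite{Mu} and improved by Xi \cite{Xi}. Blomer and Li \cite{BL} settled the case in which the second factor is the divisor function. Hu and L\"u \cite{HL} then sharpened their exponent and treated binary quadratic forms. When both ranks are at least $3$, no power saving is known. For the divisor functions $d_k$, Walsh \cite{Wa} has recently established the leading asymptotic, with a saving of a power of $\log X$.

Our starting point is \cite[Lemma 2.10]{HL}. There the complete character sum produced by Voronoi summation is viewed as a matrix, factored into finite Fourier transforms and inversions, and bounded in operator norm by Plancherel's identity. The same factorization shows where the difficulty lies in higher rank. A modulus $q$ enters the circle method through
\begin{align}\label{eq:intro}
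\frac1q\sum_{a\bmod q}e\Big(\frac{ah}q\Big)\mathcal S_1\Big(\frac aq\Big)\mathcal S_2\Big(-\frac aq\Big)=\sum_{j\in\Z}D(h+jq),
\end{align}
where $\mathcal S_i(\alpha)=\sum_m\lambda_{\pi_i}(m)V_i(m/X)e(m\alpha)$. If $n_1=n_2=n$, Voronoi summation turns \eqref{eq:intro} into a bilinear form in two variables of length $q^n/X$, with an essentially unitary kernel modulo $q$. For $X\ge q^{n-1}$, Plancherel's identity gives $O(X^{1+\ee})$, which is precisely the trivial bound for $D(h)$. Square-root cancellation in the individual entries does better only when $X>q^{n-1/2}$.

We show that for smooth moduli the Plancherel bound can be beaten as soon as the dual sums are shorter than $q$ by a small power. Our main result is the following.

\begin{theo}\label{T1}
For $i=1,2$, let $\pi_i$ be a Hecke--Maass cusp form for $\SL(n_i,\Z)$ with $n_i\ge2$, and let $V_i$ be a smooth function supported on $[1,2]$. For every $0<\eta<1$ there is $\delta=\delta(\eta,n_1,n_2)>0$ with the following property. Let $q$ be squarefree with all prime factors at most $q^{\eta/4}$, let $h$ be an integer with $(h,q)\le q^{1-\eta}$, and let $X_i\ge q^{n_i-1+\eta}$. Then
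\begin{align*}
\sum_{m_2\equiv m_1+h\bmod q}\lambda_{\pi_1}(m_1)\lambda_{\pi_2}(m_2)V_1\Big(\frac{m_1}{X_1}\Big)V_2\Big(\frac{m_2}{X_2}\Big)\ll(X_1X_2)^{1/2}q^{-\delta},
\end{align*}
where the implied constant depends on $\pi_1,\pi_2,V_1,V_2$ and $\eta$.
\end{theo}

The moduli in question have positive density, and the Ramanujan conjecture is not assumed. Some condition on $h$ is needed, since for $h=0$ and $\pi_2=\widetilde\pi_1$ the sum is a variance. Covariances of this type were studied by Fouvry, Ganguly, Kowalski and Michel \cite{FGKM} for $\GL(2)$, and moments of a single progression sum by Kowalski and Ricotta \cite{KR} for $\GL(n)$. Both papers take $q$ prime and $X$ close to $q^n$.

For $\GL(3)\times\GL(3)$, Theorem \ref{T1} gives a power saving in \eqref{eq:intro} for smooth $q\le X^{1/2-\ee}$, while pointwise estimates reach $q\le X^{2/5-\ee}$. This falls short of a bound for the individual sum $D(h)$. The circle method needs moduli of size at least $X^{1/2}$, which corresponds to $\eta\le0$, and we have not been able to cross that point.

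The same method applies to bilinear forms with the hyper-Kloosterman sums
\begin{align*}
\Kl_k(a;q)=q^{-(k-1)/2}\sum_{x_1\cdots x_k\equiv a\bmod q}e\Big(\frac{x_1+\dots+x_k}q\Big),\qquad(a,q)=1.
\end{align*}
For variables of lengths $M,N\le q$, the two standard bounds for the operator norm are $(MN)^{1/2}q^\ee$, from Deligne's estimate, and $q^{1/2}$, from Plancherel's identity. Much work has been devoted to improving them when $M$ and $N$ are near $q^{1/2}$; see \cite{BM,BP,KMS,MQW,Pa}. For $k=2$ and suitably factorable $q$, the estimate of Blomer and Mili\'cevi\'c \cite{BM} beats Plancherel's bound up to $M=N=q^{2/3-\ee}$. For $k=2$ and prime $q$, Shkredov \cite{Sh} reached $q^{1-\eta}$ by means of expansion in $\SL_2(\mathbb F_q)$. That group structure is special to $k=2$, and we know of no comparable result for $k\ge3$. Our second result treats all $k$.

\begin{theo}\label{T2}
For every $0<\eta<1$ there is $\delta=\delta(\eta)>0$ with the following property. Let $k\ge2$, let $q$ be squarefree with all prime factors at most $q^{\eta/4}$, and let $(a,q)=1$. Then, for any complex sequences $\alpha,\beta$ supported on intervals of length at most $q^{1-\eta}$,
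\begin{align*}
\sum_{(mn,q)=1}\alpha_m\beta_n\Kl_k(amn;q)\ll_{k,\eta}q^{1/2-\delta}\|\alpha\|\|\beta\|.
\end{align*}
\end{theo}

The range is optimal. For odd $q$ the complete matrix has norm exactly $q^{1/2}$, and cutting it into blocks shows that necessarily $\delta\le\eta$. The value of $\delta$ that we obtain is exponentially small in $1/\eta$.

We also give an application to central values. Write $\gs(\chi)=\tau(\chi)/\sqrt q$ for the normalized Gauss sum. First moments twisted by powers of $\gs(\chi)$ were used in \cite{BFKMMS} to prove non-vanishing with a prescribed argument. The corresponding second moments involve bilinear forms of all lengths up to $q$.

\begin{theo}\label{T3}
Let $f$ be a holomorphic Hecke cusp form for $\SL(2,\Z)$, and let $I$ be an arc of the unit circle. Let $q\to\infty$ through odd squarefree integers whose largest prime factor is $q^{o(1)}$ and for which $\sum_{p\mid q}1/p$ is bounded. Then, with $\chi$ running over primitive characters,
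\begin{align*}
\sumstar_{\substack{\chi\bmod q\\ \gs(\chi)\in I}}|L(\tfrac12,f\times\chi)|^2\sim\frac{|I|}{2\pi}\sumstar_{\chi\bmod q}|L(\tfrac12,f\times\chi)|^2.
\end{align*}
\end{theo}

Let us describe the main points of the proofs. All three theorems follow from Proposition \ref{prop:main}, which bounds $\langle Wu,v\rangle$ when $W=\bigotimes_{p\mid q}W_p$ is essentially unitary and $u,v$ are supported on intervals of length $q^{1-\eta}$. Let $E_t$ be multiplication by $e(tz/q)$. For $t$ much smaller than $q^\eta$, the vector $u$ is almost an eigenvector of $E_t$. Averaging over $t$ and applying Cauchy's inequality therefore replaces $W$ by $WE_tW^*$. If $t$ is a multiple of a small divisor of $q$, the new operator is the identity at the primes of that divisor, and it stays diagonal there in all later steps. After $O(1/\eta)$ steps, only one small factor of $q$ is left.

This is modelled on the $q$-van der Corput method of Heath-Brown \cite{HB} and Graham and Ringrose \cite{GR}; see \cite{WX} for its extension to trace functions. The difference is that we multiply operators rather than their entries, so that unitarity is kept at every step. The use of the approximate symmetry of an interval also underlies \cite{Pa,Sh}.

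At the remaining primes we must show that the iterated conjugates have small diagonal entries. This is false for the Fourier transform, and so is Theorem \ref{T2} for $k=1$. In our cases each column is obtained from a delta function by a long sequence of Fourier transforms and monomial operations. We follow the ranks $r_i$ of the underlying sheaves, using the formulae of Laumon and Katz, and show that $r_{i+1}\ge2r_i-r_{i-1}$. Hence a column never returns to a delta function. Only sheaves in one variable are needed.

\section{Preliminaries}

This section collects the standard facts on automorphic forms and trace functions that we use, and then describes our character sums as matrices.

We write $e_q(z)=e(z/q)=e^{2\pi iz/q}$, and $\tau_2$ for the divisor function. A star on a sum over characters restricts it to primitive characters. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm of a vector, for the counting measure, or the operator norm of a matrix. We write $\bar x$ for a multiplicative inverse, with the convention $\bar0=0$ in $\Fp$. The value of $\ee>0$ may change from one occurrence to the next.

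\subsection{Preliminaries on $\SL(n,\Z)$ Maass forms}

Let $\pi$ be a Hecke--Maass cusp form for $\SL(n,\Z)$, $n\ge2$. Rankin--Selberg theory gives
\begin{align}\label{eq:RS}
\sum_{m\le x}|\lambda_\pi(m)|^2\ll x^{1+\ee}.
\end{align}
Put $\theta=\frac12-\frac1{n^2+1}$. By Luo, Rudnick and Sarnak \cite{LRS}, the Satake parameters at $p$ have modulus at most $p^\theta$, and the archimedean parameters have real part at most $\theta$ in absolute value. Define a multiplicative function $\mu_\pi$ by $L_p(s,\pi)^{-1}=\sum_{j=0}^n\mu_\pi(p^j)p^{-js}$. Since the Satake parameters have product $1$,
\begin{align}\label{eq:mu}
|\mu_\pi(p^j)|\le2^np^{\theta\min(j,n-1)}.
\end{align}
We use Voronoi summation in its multiplicative form.

\begin{lemma}\label{lem:voronoi}
Let $V$ be smooth and supported on $[1,2]$, let $d\ge1$ and $X>0$. There is a sequence $(v(k))_{k\ne0}$ such that
\begin{align*}
\sum_m\lambda_\pi(m)\chi(m)V\Big(\frac mX\Big)=\gs(\chi)^n\sum_{k\ne0}v(k)\overline\chi(k)
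\end{align*}
for every primitive $\chi$ modulo $d$, and for every $A\ge0$,
\begin{align*}
v(k)\ll_{\pi,V,A}X^{1/2}\frac{|\lambda_\pi(|k|)|}{|k|^{1/2}}\Big(1+\frac{|k|X}{d^n}\Big)^{-A}.
\end{align*}
\end{lemma}

\begin{proof}
The function $L(s,\pi\times\chi)$ is entire and satisfies
\begin{align*}
L(s,\pi\times\chi)=\gs(\chi)^nd^{n(1/2-s)}\gamma_\pm(s)L(1-s,\widetilde\pi\times\overline\chi),\qquad\pm1=\chi(-1).
\end{align*}
Here $\gamma_\pm$ depends only on $\pi$ and the sign, and it is holomorphic and of polynomial growth on vertical strips in $\Re s\le1/2$. By Mellin inversion, our sum equals $\gs(\chi)^n\sum_{k\ge1}v_\pm(k)\overline\chi(k)$, where
\begin{align*}
v_\pm(k)=\frac{d^{n/2}\,\overline{\lambda_\pi(k)}}{k}\cdot\frac1{2\pi i}\int_{(-1)}\widetilde V(s)\gamma_\pm(s)\Big(\frac{kX}{d^n}\Big)^s\,ds.
\end{align*}
Put $v(k)=\frac12(v_+(k)+v_-(k))$ and $v(-k)=\frac12(v_+(k)-v_-(k))$. The bound follows on moving the contour to $\Re s=1/2$ or $\Re s=1/2-A$.
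\end{proof}

\subsection{Trace functions}

By a \emph{sheaf} we shall always mean a geometrically irreducible middle-extension $\ell$-adic sheaf $\cF$ on $\mathbb P^1/\Fp$, pure of weight $0$ and of rank $r(\cF)\ge1$. Its trace function on $\Fp$ satisfies $|t_\cF|\le r(\cF)$. Its conductor is the sum of the rank, the number of singularities and the Swan conductors. For $x\in\mathbb P^1(\overline{\mathbb F}_p)$, put
\begin{align*}
a_x(\cF)=r(\cF)-\dim\cF_x+\operatorname{Swan}_x(\cF)\ge0.
\end{align*}
Let $F$ be the unitary Fourier transform on $\ell^2(\Fp)$,
\begin{align*}
(Fu)(y)=p^{-1/2}\sum_xu(x)e_p(xy).
\end{align*}
We call $\cF$ \emph{linear} if it is geometrically isomorphic to the Artin--Schreier sheaf of a function $bx$. In that case $t_\cF$ is a constant multiple of an additive character, and $Ft_\cF$ is supported at one point.

\begin{lemma}\label{lem:sheaves}
Let $\cF$ be a sheaf of conductor at most $C$.
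\begin{enumerate}
\item If $\cF$ is not geometrically constant, then $\sum_xt_\cF(x)\ll_C\sqrt p$ and
\begin{align}\label{eq:EP}
\sum_{x\in\mathbb P^1}a_x(\cF)\ge2r(\cF).
\end{align}
\item If $\cF$ is not linear, there is a non-linear sheaf $\widehat\cF$ of conductor $O_C(1)$ with $t_{\widehat\cF}=-Ft_\cF$. The transform of $\widehat\cF$ is the pullback of $\cF$ by $x\mapsto-x$.
\item Put $\hat r(\cF)=r(\widehat\cF)$ if $\cF$ is not linear, and $\hat r(\cF)=0$ otherwise. Then
\begin{align}\label{eq:rank}
\hat r(\cF)\ge\sum_{x\ne\infty}a_x(\cF).
\end{align}
\end{enumerate}
\end{lemma}

The estimate in (1) is Deligne's theorem \cite{De}. Inequality \eqref{eq:EP} is the Euler--Poincar\'e formula, since $H^0$ and $H^2$ vanish. For (2), see \cite[Chapter 8]{Ka1} and \cite[Lemma 8.1, Proposition 8.2]{FKM}. Part (3) follows from \cite[Lemma 7.3.9]{Ka2}, by which the two sides of \eqref{eq:rank} differ by the sum of $\max(\lambda-1,0)$ over the breaks $\lambda$ at infinity. For linear sheaves both sides vanish. The same statements hold for $F^{-1}$, with the same value of $\hat r$.

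\subsection{The character sums as matrices}

For squarefree $q$ and $n\ge1$, define a symmetric matrix on $\Z/q\Z$ by
\begin{align*}
H_{n,q}(x,y)=\frac1{\varphi(q)}\sumstar_{\chi\bmod q}\gs(\chi)^n\overline\chi(xy).
\end{align*}
It sends each primitive $\chi$ to $\gs(\chi)^n\overline\chi$ and annihilates their orthogonal complement. Thus $\|H_{n,q}\|\le1$. The twisted multiplicativity of Gauss sums gives
\begin{align}\label{eq:CRT}
H_{n,q}(x,y)=\prod_{p\mid q}H_{n,p}\big(\overline{(q/p)}^{\,n}x,y\big).
\end{align}

Now fix a prime $p$. For $c\in\Fp^\times$, we call the operator $(J_cu)(x)=u(c\bar x)$ an \emph{inversion}, and we put $J=J_1$. Let $\Pi$ be the orthogonal projection onto the span of the non-principal characters. Its kernel is spanned by the constants and the delta function $\delta_0$. For non-principal $\chi$ we have $F\chi=\gs(\chi)\overline\chi$ and $J\overline\chi=\chi$. Hence $\Pi$ commutes with $F$ and with all inversions, and
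\begin{align}\label{eq:H}
H_{n,p}=\Pi(FJ)^{n-1}F.
\end{align}

\begin{defi}
A \emph{letter} is a unitary operator $(Bu)(x)=\xi(x)u(\sigma x)$, with $|\xi|=1$ and $\sigma$ a permutation of $\Fp$, which outside a set of exceptional points $x$ has one of the following forms.
\begin{enumerate}
\item[(I)] $\xi(x)=1$ and $\sigma x=\gamma x$, where $\gamma\in\mathrm{PGL}_2(\Fp)$ and $\gamma\infty\ne\infty$.
\item[(II)] $\xi(x)=e_p(\phi(x))$ and $\sigma x=\gamma x$, where $\gamma$ is affine and $\phi(x)=\sum_{y\in\Fp}c_y/(x-y)$ is a nonzero rational function over $\Fp$.
\end{enumerate}
Its \emph{complexity} is the number of exceptional points plus, in case (II), the number of poles. A \emph{word} is a product $F^{\pm1}B_lF^{\pm1}\cdots B_1F^{\pm1}$ in which $l\ge0$ letters alternate with $l+1$ Fourier transforms.
\end{defi}

Inversions are letters of type (I). The inverse of a letter is a letter of the same complexity, so the inverse of a word is a word.

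\begin{defi}\label{def:admissible}
An operator $W$ on $\ell^2(\Fp)$ is \emph{$C$-admissible} if $\|W\|\le1$ and
\begin{align*}
\|W-\Pi PUP'\Pi\|\le p^{-1/2}.
\end{align*}
Here $U$ is a word with at most $C$ letters, each of complexity at most $C$, and each of $P,P'$ is the identity or an inversion. If $P'$ is the identity, we require $U$ to contain at least one letter.
\end{defi}

\begin{lemma}\label{lem:examples}
Let $b,c\in\Fp^\times$. The matrices with the following $(x,y)$-entries are $C$-admissible, with $C$ depending only on $n,n'$:
\begin{enumerate}
\item $H_{n,p}(cx,y)$ and $p^{-1/2}\Kl_n(cxy;p)\mathbf 1_{xy\ne0}$, for $n\ge2$;
\item $H_{n,p}(cx,\bar y)$ and $H_{n,p}(c\bar x,\bar y)$, for $n\ge1$;
\item $\sum_{a\in\Fp}H_{n',p}(x,a)H_{n,p}(ca+b,y)$, for $n,n'\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first matrix in (1) is obtained from \eqref{eq:H} by replacing the leftmost $J$ with $J_c$. The second differs from it by $(-1)^np^{-n/2}$ times the projection onto the principal character, so it also has norm at most $1$. The matrices in (2) are $H_{n,p}J_c$ and $J_cH_{n,p}J$.

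The matrix in (3) is $H_{n',p}AH_{n,p}$, where $(Au)(a)=u(ca+b)$. Orthogonality gives $(FAFu)(x)=e_p(-b\bar cx)u(-\bar cx)$. Therefore $B=JFAFJ$ acts by
\begin{align*}
(Bu)(x)=e_p(-b\bar c\,\bar x)\,u(-cx),
\end{align*}
and this is a letter of type (II) because $b\ne0$. By \eqref{eq:H}, our matrix equals
\begin{align*}
\Pi(FJ)^{n'-2}FBF(JF)^{n-2}\Pi.
\end{align*}
This proves the lemma.
\end{proof}

\section{An operator norm bound on intervals}

In this section we prove the following estimate. By the Chinese remainder theorem, we identify $\ell^2(\Z/q\Z)$ with $\bigotimes_{p\mid q}\ell^2(\Fp)$.

\begin{prop}\label{prop:main}
Let $L\ge1$ be an integer, and put $s=2L+1$ and $\delta_L=2^{-s}/(2s+5)$. Let $Y\ge2$, and let $q\le Y^L$ be squarefree with all prime factors at most $Y$. Let $W=\bigotimes_{p\mid q}W_p$ with $\|W_p\|\le1$. Suppose that the product of the primes $p\mid q$ for which $W_p$ is $C$-admissible is at least $Y$. Then
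\begin{align*}
\langle Wu,v\rangle\ll_{C,L}Y^{-\delta_L}\|u\|\|v\|
\end{align*}
for all $u,v\in\ell^2(\Z/q\Z)$ supported on intervals of length at most $q/Y^3$.
\end{prop}

\subsection{Iterated conjugates at a single prime}

We first record how a letter changes the rank of the Fourier transform.

\begin{lemma}\label{lem:convex}
Let $\cF$ be a sheaf of conductor at most $C$, and let $B$ be a letter of complexity at most $C$. There is a sheaf $\cG$ of conductor $O_C(1)$ with $r(\cG)=r(\cF)$ such that $Bt_\cF=t_\cG$ outside $O_C(1)$ points. If $\cF$ is not geometrically constant, then
\begin{align*}
\hat r(\cG)\ge2r(\cF)-\hat r(\cF).
\end{align*}
\end{lemma}

\begin{proof}
In case (I), take $\cG=\gamma^*\cF$. The point $\gamma^{-1}\infty$ is finite, so \eqref{eq:rank} and \eqref{eq:EP} give
\begin{align*}
\hat r(\cG)\ge a_{\gamma^{-1}\infty}(\cG)=a_\infty(\cF)\ge2r(\cF)-\sum_{x\ne\infty}a_x(\cF)\ge2r(\cF)-\hat r(\cF).
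\end{align*}

In case (II), let $\cG$ be the middle extension of the tensor product of $\gamma^*\cF$ with the Artin--Schreier sheaf of $\phi$. Let $y$ be a pole of $\phi$. Split the local monodromy of $\gamma^*\cF$ at $y$ into its part with breaks at least $1$, of dimension $r'$, and its part with breaks less than $1$, of dimension $r''$. The first part has no inertia invariants and has Swan conductor at least $r'$, so $a_{\gamma y}(\cF)\ge2r'$. Since the pole is simple, the twist makes all breaks of the second part equal to $1$, so $a_y(\cG)\ge2r''$. Both $y$ and $\gamma y$ are finite. Hence \eqref{eq:rank} gives $\hat r(\cF)+\hat r(\cG)\ge2r'+2r''=2r(\cF)$.
\end{proof}

For $t\in\Fp$, let $E_t$ be multiplication by $e_p(tx)$.

\begin{lemma}\label{lem:flat}
Let $W^{(0)}$ be $C$-admissible, let $s\ge1$, and let $t_1,\dots,t_s\in\Fp^\times$. Define
\begin{align}\label{eq:iterate}
W^{(j)}=W^{(j-1)}E_{t_j}(W^{(j-1)})^*,\qquad1\le j\le s.
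\end{align}
Then every entry of $W^{(s)}$ is $O_{C,s}(p^{-1/2})$.
\end{lemma}

\begin{proof}
In this proof, ``bounded'' and all implied constants refer to $C$ and $s$. We may assume that $p$ is large and that $W^{(0)}=\Pi PUP'\Pi$. Let $\widetilde W^{(j)}$ be the unitary operators defined by \eqref{eq:iterate} from $\widetilde W^{(0)}=PUP'$.

\emph{Step 1: removal of the projections.} Call a vector \emph{elementary} if, up to a factor of modulus $1$, it is a delta function or equals $p^{-1/2}t_\cF$ for a sheaf of bounded conductor. By Lemmas \ref{lem:sheaves} and \ref{lem:convex}, the operators $F^{\pm1}$, the operators $E_t$ and the letters of bounded complexity take elementary vectors to elementary vectors, up to an error of norm $O(p^{-1/2})$. Moreover,
\begin{align*}
\|u-\Pi u\|\ll|u(0)|+p^{-1/2}\Big|\sum_xu(x)\Big|.
\end{align*}
For elementary $u$, Lemma \ref{lem:sheaves}(1) shows that this is $O(p^{-1/2})$, unless $u$ is constant or a multiple of $\delta_0$. In those two cases $\Pi u=0$.

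Now $W^{(s)}$ is a product of a bounded number of such operators and copies of $\Pi$. Deleting the latter gives $\widetilde W^{(s)}$. Applying the factors to $\delta_z$ one at a time, we see that $W^{(s)}\delta_z$ is within $O(p^{-1/2})$ in norm of either $0$ or $\widetilde W^{(s)}\delta_z$. Also $W^{(s)}\delta_0=0$, since the rightmost factor is $\Pi$. It remains to bound the entries of $\widetilde W^{(s)}\delta_z$ for $z\ne0$.

\emph{Step 2: the iterates are words.} Let $(Tu)(x)=u(x+t)$ with $t\ne0$, and let $B$ be a letter of bounded complexity. We claim that $BTB^{-1}$ is a letter, of at most twice the complexity. In case (I) it corresponds to the map $x\mapsto\gamma^{-1}(\gamma x+t)$, whose only fixed point is $\gamma^{-1}\infty\ne\infty$. In case (II), outside the exceptional points,
\begin{align*}
(BTB^{-1}u)(x)=e_p\big(\phi(x)-\phi(x+t')\big)u(x+t')
\end{align*}
for some $t'\ne0$. The function $\phi(x)-\phi(x+t')$ is nonzero, since otherwise $\phi$ would have $p$ poles. This proves the claim.

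We have $\widetilde W^{(1)}=PU_1P^{-1}$ with $U_1=U(P'E_{t_1}P'^{-1})U^{-1}$. If $P'=J_c$, the middle factor is multiplication by $e_p(t_1c\bar x)$, a letter of type (II). If $P'$ is the identity, then $U$ ends in $B_1F^{\pm1}$, and
\begin{align*}
B_1F^{\pm1}E_{t_1}F^{\mp1}B_1^{-1}=B_1TB_1^{-1}
\end{align*}
for a nontrivial translation $T$. This is a letter by the claim. In both cases $U_1$ is a word with at least one letter. Thus $PU_1P^{-1}$ again has the shape required in Definition \ref{def:admissible}. By induction, $\widetilde W^{(s)}=PU_sP^{-1}$, where $U_s$ is a word with a bounded number of letters of bounded complexity.

\emph{Step 3: growth of the ranks.} Since $P$ permutes the nonzero points, it suffices to consider $U_s\delta_z$ for $z\ne0$. Write $U_s=F^{\pm1}B_l\cdots B_1F^{\pm1}$. The first Fourier transform produces $p^{-1/2}t_{\cF_0}$, where $\cF_0$ is linear and not geometrically constant. Put $r_{-1}=\hat r(\cF_0)=0$ and $r_0=r(\cF_0)=1$.

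Suppose that after $i$ letters and $i+1$ Fourier transforms we have reached $\pm p^{-1/2}t_{\cF_i}$, up to an error of norm $O(p^{-1/2})$. Suppose also that $\cF_i$ is not geometrically constant and that $r(\cF_i)=r_i>r_{i-1}=\hat r(\cF_i)$. Lemma \ref{lem:convex}, applied to $B_{i+1}$, gives a sheaf $\cG$ of rank $r_i$ with
\begin{align*}
r_{i+1}:=\hat r(\cG)\ge2r_i-r_{i-1}>r_i.
\end{align*}
In particular $\cG$ is not linear. Its transform $\cF_{i+1}$ has rank $r_{i+1}\ge2$, so it is not geometrically constant, and $\hat r(\cF_{i+1})=r_i$. This completes the induction.

Consequently $U_s\delta_z$ is within $O(p^{-1/2})$ in norm of $\pm p^{-1/2}t_{\cF_l}$, where $\cF_l$ has bounded conductor. All its entries are therefore $O(p^{-1/2})$.
\end{proof}

\subsection{The van der Corput iteration}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Assume $\|u\|=\|v\|=1$. There is a product $q_0$ of admissible primes with $Y^{1/2}\le q_0\le Y$. Indeed, either a single admissible prime lies in this range, or we multiply smaller ones until the product first reaches $Y^{1/2}$. Next, start from the prime factors of $q/q_0$ and merge two factors whenever their product is at most $Y$. At the end at most one factor is below $Y^{1/2}$. Adding factors equal to $1$ if necessary, we obtain
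\begin{align*}
q=q_0q_1\cdots q_s,\qquad q_j\le Y.
\end{align*}
By the polar decomposition, a matrix of norm at most $1$ is the average of two unitary matrices. We may therefore assume that $W_p$ is unitary for every $p\nmid q_0$.

For $t\in\Z$, now let $E_t$ be multiplication by $e_q(tz)$ on $\ell^2(\Z/q\Z)$. Its factor at $p$ is multiplication by $e_p(t\,\overline{(q/p)}\,z)$, which is the identity exactly when $p\mid t$. If $w$ is a unit vector supported on an interval $[z_0,z_0+q/Y^3]$, then
\begin{align}\label{eq:invariance}
\|e_q(-tz_0)E_tw-w\|\ll Y^{-1}\qquad(|t|\le Y^2).
\end{align}

Let $M$ be any operator of norm at most $1$, and let $1\le j\le s$. We average \eqref{eq:invariance} over $t=iq_j$ with $1\le i\le q_0$ and apply Cauchy's inequality. This gives
\begin{align*}
|\langle Mw,v\rangle|^2&\ll\Big\|\frac1{q_0}\sum_{i\le q_0}e_q(iq_jz_0)E_{iq_j}^*M^*v\Big\|^2+Y^{-2}\\
&\le\frac1{q_0^2}\sum_{i,i'\le q_0}\big|\langle ME_{(i'-i)q_j}M^*v,v\rangle\big|+Y^{-2}.
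\end{align*}
Put $G=q_0^{1/(s+2)}$ and $\kappa=Y^{-1/(2s+5)}$. The proportion of pairs with $(i'-i,q_0)>G$ is at most $\tau_2(q_0)/G\ll\kappa$. Since $(q_j,q_0)=1$, there is an integer $t$ such that
\begin{align}\label{eq:step}
q_j\mid t,\qquad(t,q_0)\le G,\qquad|\langle Mw,v\rangle|^2\ll|\langle ME_tM^*v,v\rangle|+\kappa.
\end{align}

We apply \eqref{eq:step} for $j=1,\dots,s$ in turn, with $w=u$ at the first step and $w=v$ afterwards. We obtain integers $t_1,\dots,t_s$ and operators
\begin{align*}
W^{(0)}=W,\qquad W^{(j)}=W^{(j-1)}E_{t_j}(W^{(j-1)})^*
\end{align*}
for which
\begin{align}\label{eq:iterated}
|\langle Wu,v\rangle|^{2^s}\ll|\langle W^{(s)}v,v\rangle|+\kappa.
\end{align}
Each $W^{(j)}$ is a tensor product over $p\mid q$. If $p\mid q_j$, the factor of $E_{t_j}$ at $p$ is the identity. By unitarity, so is the factor of $W^{(j)}$, and all later iterates are diagonal at $p$. Hence
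\begin{align}\label{eq:support}
W^{(s)}(z,z')=0\quad\text{unless}\quad z\equiv z'\bmod q/q_0.
\end{align}

Using \eqref{eq:invariance} once more, we have
\begin{align*}
\langle W^{(s)}v,v\rangle&=\frac1{q_0}\sum_{i\le q_0}\langle W^{(s)}E_iv,E_iv\rangle+O(Y^{-1})\\
&=\sum_{z,z'}W^{(s)}(z,z')v(z')\overline{v(z)}\cdot\frac1{q_0}\sum_{i\le q_0}e_q\big(i(z'-z)\big)+O(Y^{-1}).
\end{align*}
By \eqref{eq:support}, the sum over $i$ is a complete sum modulo $q_0$, and it forces $z=z'$. Lemma \ref{lem:flat} applies at every prime $p\mid q_0$ not dividing $t_1\cdots t_s$, and the product of these primes is at least $q_0/G^s=G^2$. At the other primes the entries are at most $1$. Thus
\begin{align*}
|\langle W^{(s)}v,v\rangle|\ll\max_z|W^{(s)}(z,z)|+Y^{-1}\ll q_0^\ee G^{-1}+Y^{-1}\ll\kappa.
\end{align*}
Inserting this into \eqref{eq:iterated} proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{T1}}

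We may assume that $q$ is large. For $i=1,2$, put
\begin{align*}
\Delta^{(i)}(a)=\sum_{m\equiv a\bmod q}\lambda_{\pi_i}(m)V_i\Big(\frac m{X_i}\Big).
\end{align*}
The sum to be estimated is $S=\sum_{a\bmod q}\Delta^{(1)}(a)\Delta^{(2)}(a+h)$. We drop the index $i$ for the moment and decompose $\Delta$ according to the conductor.

If $(a,q)=g$, we detect the congruence by characters modulo $q/g$ and pass to primitive characters. This gives $\Delta=\sum_{d\mid q}\Delta_d$, where
\begin{align*}
\Delta_d(a)=\frac1{\varphi(q/g)}\sumstar_{\chi\bmod d}\overline\chi(a)\sum_{(m,q/d)=g}\lambda_\pi(m)\chi(m)V\Big(\frac mX\Big),\qquad g=(a,q/d).
\end{align*}
Write $q/d=gg'$. Since $q$ is squarefree,
\begin{align*}
\sum_{(m,q/d)=g}\frac{\lambda_\pi(m)}{m^s}&=L(s,\pi)\prod_{p\mid g'}L_p(s,\pi)^{-1}\prod_{p\mid g}\big(1-L_p(s,\pi)^{-1}\big)\\
&=\mu(g)L(s,\pi)\sum_{g\mid t\mid(q/d)^n}\frac{\mu_\pi(t)}{t^s}.
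\end{align*}
Let $v_{d,t}$ be the sequence of Lemma \ref{lem:voronoi} for the modulus $d$ and the length $X/t$. Then
\begin{align}\label{eq:Delta}
\Delta_d(a)=\frac{\mu(g)}{\varphi(g')}\sum_{g\mid t\mid(q/d)^n}\mu_\pi(t)\sum_{k\ne0}H_{n,d}(a\bar t,k)v_{d,t}(k).
\end{align}
There are $O(q^\ee)$ values of $t$. With an error $O(X^{1/2}q^{-100})$ we may, and do, truncate $v_{d,t}$ to
\begin{align}\label{eq:length}
|k|\le q^\ee\frac{d^nt}X\le\frac{q^{n+\ee}}X\le q^{1-\eta+\ee}.
\end{align}
By \eqref{eq:RS}, we have
\begin{align}\label{eq:vnorm}
\|v_{d,t}\|\ll q^\ee(X/t)^{1/2}.
\end{align}

Let $1\le Z\le q^{\eta/10}$ be a parameter. We write
\begin{align*}
S=\sum_{d_1,d_2\mid q}\ \sum_{a\bmod q}\Delta^{(1)}_{d_1}(a)\Delta^{(2)}_{d_2}(a+h)=S_1+S_2,
\end{align*}
where $S_1$ contains the terms with $q/d_1\le Z$ and $q/d_2\le Z$, and $S_2$ contains the rest.

\subsection{Estimation of $S_2$}

By \eqref{eq:length}, each class modulo $d$ contains $O(1+q^\ee d^{n-1}t/X)$ values of $k$. Since $X\ge q^{n-1}$, the reduction of $v_{d,t}$ modulo $d$ has norm
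\begin{align*}
\ll q^\ee X^{1/2}\big(t^{-1/2}+(q/d)^{-(n-1)/2}\big).
\end{align*}
By \eqref{eq:mu}, we have $\mu_\pi(t)\ll q^\ee\min\big(t^\theta,(q/d)^{(n-1)\theta}\big)$. There are $\varphi(g')$ classes $a$ modulo $q/d$ with $(a,q/d)=g$. Using $\|H_{n,d}\|\le1$ and $t\ge g$ in \eqref{eq:Delta}, we obtain
\begin{align*}
\|\Delta_d\|&\ll q^\ee X^{1/2}\sum_{gg'=q/d}g'^{-1/2}\Big(g^{\theta-1/2}+(q/d)^{(n-1)(\theta-1/2)}\Big)\\
&\ll q^\ee X^{1/2}(q/d)^{\theta-1/2}.
\end{align*}
Put $\nu=1/(\max(n_1,n_2)^2+1)$. Cauchy's inequality now gives
\begin{align}\label{eq:S2}
S_2\ll q^\ee(X_1X_2)^{1/2}Z^{-\nu}.
\end{align}

\subsection{Estimation of $S_1$}

Fix $d_1,d_2$ with $q/d_i\le Z$, and put $r=(d_1,d_2)$, so that $q/r\le Z^2$. Fix also the class of $a$ modulo $q/r$. This determines the value of $g$ in \eqref{eq:Delta} for both factors. Finally, fix the two variables $t=t_1,t_2$.

We factor $H_{n_i,d_i}$ by \eqref{eq:CRT}. The primes dividing $d_i/r$ contribute a function of $k$ alone, bounded by $1$. We absorb it into $v_{d_i,t_i}$, together with the coefficient $\mu(g)\mu_{\pi_i}(t_i)/\varphi(g')$. By \eqref{eq:mu} and \eqref{eq:vnorm}, the resulting vector $u_i$ satisfies
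\begin{align*}
\|u_i\|\ll q^\ee X_i^{1/2},
\end{align*}
and it is supported on $|k|\le q^{1-\eta+\ee}$. The remaining sum over $a$ modulo $r$ equals
\begin{align}\label{eq:form}
\sum_{k_1,k_2}u_1(k_1)u_2(k_2)\prod_{p\mid r}W_p(k_2,k_1),
\end{align}
where, for certain $c_p,c_p'\in\Fp^\times$,
\begin{align*}
W_p(k_2,k_1)=\sum_{a\in\Fp}H_{n_2,p}\big(k_2,c_p'(a+h)\big)H_{n_1,p}(c_pa,k_1).
\end{align*}
Each $W_p$ has norm at most $1$. If $p\nmid h$, taking $c_p'(a+h)$ as the new variable shows that $W_p$ is admissible, by Lemma \ref{lem:examples}(3).

We apply Proposition \ref{prop:main} to the modulus $r$, with $Y=q^{\eta/4}$ and $L=\lceil4/\eta\rceil$. The product of the admissible primes is at least
\begin{align*}
\frac r{(r,h)}\ge\frac{q^\eta}{Z^2}\ge Y.
\end{align*}
Moreover $r/Y^3\ge q^{1-19\eta/20}$, which exceeds the lengths of the supports when $\ee$ is small. In particular the supports inject into $\Z/r\Z$. Therefore \eqref{eq:form} is $O(q^\ee(X_1X_2)^{1/2}Y^{-\delta_L})$. Summing over the $O(q^\ee Z^2)$ choices made above, we get
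\begin{align}\label{eq:S1}
S_1\ll q^\ee(X_1X_2)^{1/2}Z^2Y^{-\delta_L}.
\end{align}

\subsection{The endgame}

Take $Z=Y^{\delta_L/3}$, which is at most $q^{\eta/10}$. By \eqref{eq:S2} and \eqref{eq:S1},
\begin{align*}
S\ll(X_1X_2)^{1/2}q^{-\nu\eta\delta_L/12+\ee}.
\end{align*}
Thus Theorem \ref{T1} holds with $\delta=\nu\eta\delta_L/13$.

\section{Proof of Theorem \ref{T2}}

By the Chinese remainder theorem,
\begin{align*}
q^{-1/2}\Kl_k(amn;q)\mathbf 1_{(mn,q)=1}=\prod_{p\mid q}p^{-1/2}\Kl_k\big(a\overline{(q/p)}^{\,k}mn;p\big)\mathbf 1_{p\nmid mn}.
\end{align*}
Every factor is admissible by Lemma \ref{lem:examples}(1). For large $q$, we apply Proposition \ref{prop:main} with $Y=q^{\eta/4}$ and $L=\lceil4/\eta\rceil$, noting that $q^{1-\eta}\le q/Y^3$. This gives Theorem \ref{T2} with $\delta=\eta\delta_L/4$.

\section{Proof of Theorem \ref{T3}}

For an integer $k\ge0$, put
\begin{align*}
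\mathcal M_k=\sumstar_{\chi\bmod q}\gs(\chi)^k|L(\tfrac12,f\times\chi)|^2.
\end{align*}
The moment $\mathcal M_0$ is known with a power-saving error term; see \cite{BM}, or \cite{MQW,Pa} for arbitrary moduli. Its main term is a positive constant times $\varphi^*(q)(\log q+O(\log\log q))$, multiplied by positive Euler factors $1+O(1/p)$ at the primes $p\mid q$. Here $\varphi^*(q)=\prod_{p\mid q}(p-2)$. Under our hypotheses, therefore, $\mathcal M_0\asymp q\log q$. By Weyl's criterion, it suffices to prove that $\mathcal M_k=o(q\log q)$ for each fixed $k\ge1$.

\subsection{Truncation}

Let $\omega=\pm1$ be the root number of $f$. The approximate functional equation \cite[Theorem 5.3]{IK} gives
\begin{align*}
L(\tfrac12,f\times\chi)=A(\chi)+\omega\gs(\chi)^2\overline{A(\chi)},\qquad A(\chi)=\sum_m\alpha_m\chi(m).
\end{align*}
Here $\alpha_m=\lambda_f(m)m^{-1/2}U(m/q)$ for a real function $U$ with $U(y),\,yU'(y)\ll(1+y)^{-10}$. Fix $0<\eta<1$, and let $A_0$ be the part of $A$ with $m\le q^{1-\eta}$. We use orthogonality on blocks of length $q$, together with Rankin's bound $\sum_{m\le x}\lambda_f(m)^2\ll x$. This yields
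\begin{align*}
\sum_{\chi}|A_0(\chi)|^2\ll q\log q,\qquad\sum_\chi|A(\chi)-A_0(\chi)|^2\ll q(1+\eta\log q).
\end{align*}
Hence, for $q$ large in terms of $\eta$,
\begin{align}\label{eq:Mk}
\mathcal M_k=\sumstar_{\chi\bmod q}\Big(2\gs^k|A_0|^2+\omega\gs^{k+2}\overline{A_0}^{\,2}+\omega\gs^{k-2}A_0^2\Big)+O(\sqrt\eta\,q\log q),
\end{align}
with an implied constant independent of $\eta$.

\subsection{Completion of the proof}

The three terms in \eqref{eq:Mk} are bilinear forms in the $\alpha_m$ with $m\le q^{1-\eta}$ and $(m,q)=1$. Apart from the factor $\varphi(q)$, their kernels are
\begin{align*}
H_{k,q}(m,\overline{m'}),\qquad H_{k+2,q}(m,m'),\qquad H_{k-2,q}(\overline m,\overline{m'}),
\end{align*}
the last one provided that $k\ge3$. By \eqref{eq:CRT} and Lemma \ref{lem:examples}, all local factors are admissible. The prime factors of $q$ are eventually below $Y=q^{\eta/4}$, so Proposition \ref{prop:main} bounds these forms by $O(q^{1-\delta}\log q)$ for some $\delta=\delta(\eta)>0$.

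It remains to treat the third term when $k=1$ or $k=2$. For $k=2$, we use $|\sum^*_\chi\chi(t)|\le(q,t-1)$ and Deligne's bound for $\lambda_f$. We obtain
\begin{align*}
\sumstar_{\chi\bmod q}A_0(\chi)^2\ll q+q^\ee\sum_{1<t\le q^{2-2\eta}}\frac{(q,t-1)}{\sqrt t}\ll q.
\end{align*}
For $k=1$ and $(t,q)=1$, we have
\begin{align*}
\sumstar_{\chi\bmod q}\overline{\gs(\chi)}\chi(t)=q^{-1/2}\sum_{d\mid q}\varphi(d)e_d\big(-t\,\overline{(q/d)}\big).
\end{align*}
Wilton's estimate $\sum_{m\le x}\lambda_f(m)e(m\xi)\ll x^{1/2}\log2x$ holds uniformly in $\xi$. The condition $(m,q)=1$ can be inserted by M\"obius inversion and additive characters, at the cost of a factor $\tau_2(q)$. By partial summation, the sum over one variable is then $O(q^\ee)$. Estimating the other trivially, we find that this term is $O(q^{1-\eta/2+\ee})$.

Thus $\limsup|\mathcal M_k|/(q\log q)\ll\sqrt\eta$ for every $\eta>0$. This proves Theorem \ref{T3}.

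\end{document}
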